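\documentclass[11pt]{article}
\usepackage[letterpaper, hmargin=1in, vmargin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ball}{ball}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Approximate Shortest Paths in Weighted Regions\\ of Any Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the weighted region problem in $\RR^d$ for fixed $d$. The input consists of $n$ simplices, each charging its own price per unit length, and the task is to find a cheapest path between two points. In the plane, a fully polynomial-time approximation scheme has been known since the work of Mitchell and Papadimitriou. In three dimensions, earlier schemes run in polynomial time only under restrictions on the shapes of the tetrahedra. We remove all such restrictions, in every fixed dimension. For $B$-bit coordinates and weights, we compute a $(1+\eps)$-approximate shortest path in $(nB/\eps)^{O(1)}$ time. Within the same time we build a data structure that approximates the distance between two $B$-bit query points using $O(\log(nB/\eps))$ arithmetic operations. We also prove that there is always a $(1+\eps)$-approximate shortest path with $(n/\eps)^{O(1)}$ segments, whatever the coordinates and weights may be.

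The results rest on a polynomial-size family of affine functions, called a guard system. If moving the endpoints of a path changes each guard by a small relative amount, then the whole path can be moved with them, through the same regions and at nearly the same cost. This yields an approximate Voronoi diagram on the space of \emph{pairs} of points, and distances can be computed by dynamic programming on its cells.
\end{abstract}

\section{Introduction} \label{sec:intro}

The weighted region problem models travel through a medium whose cost varies from place to place. It arises in route planning, and in three dimensions it describes the propagation of waves through layered material. Let $\TT$ be a set of $n$ closed simplices in $\RR^d$, each with a positive weight. The \emph{weight} $\omega(x)$ of a point is the least weight of a simplex containing it, or $\infty$ if there is none. The \emph{cost} of a polygonal path $\gamma$ and the \emph{distance} between two points are
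\[
    \cost(\gamma) ~=~ \int_\gamma \omega \, ds
    \qquad\text{and}\qquad
    \dist(s,t) ~=~ \inf\{\cost(\gamma) : \text{$\gamma$ joins $s$ to $t$}\}.
\]
This includes the usual formulation, in which $\TT$ is a simplicial complex and the space outside it is an obstacle. A \emph{fully polynomial-time approximation scheme} (FPTAS) finds a path of cost at most $(1+\eps)\dist(s,t)$ in time polynomial in $1/\eps$ and in the bit length of the input.

Mitchell and Papadimitriou~\cite{MiP91} introduced the problem and gave an FPTAS for $d=2$. Their analysis uses planarity, which implies that a shortest path has $O(n^2)$ segments. Later planar algorithms place Steiner points on the edges of the subdivision and search the resulting graph~\cite{AMS05,CJV15}. Approximation is natural even in the plane, since exact solutions cannot in general be expressed by radicals~\cite{DGMOS14}.

Much less is known in three dimensions. When the only weights are $1$ and $\infty$, the exact problem is NP-hard~\cite{CaR87}, and approximation schemes were given by Papadimitriou~\cite{Pap85} and Clarkson~\cite{Cla87}. For general weights, Aleksandrov, Djidjev, Maheshwari, and Sack~\cite{ADMS13} obtained a running time of $O(C n\eps^{-2.5}\log(n/\eps)\log^3(1/\eps))$. The factor $C$ grows polynomially with the aspect ratios of the tetrahedra, so it can be exponential in the input length. Cheng, Chiu, Jin, and Vigneron~\cite{CCJV17} showed how to tolerate skinny tetrahedra if they are scattered. Their algorithm runs in polynomial time when each connected group of skinny tetrahedra has size at most a sufficiently small multiple of $\log\log n$. To our knowledge these are the best results available, and the existence of an FPTAS for arbitrary three-dimensional inputs has remained open.

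In this paper we give an FPTAS in every fixed dimension. Our starting point is the approach of Arya, Mount, Vigneron, and Xia~\cite{AMVX26} to approximate Voronoi diagrams (AVDs)~\cite{Har01} in doubling spaces. They cover the ambient space by cells that are small compared with their distance to the sites, using auxiliary points of that space, so that one stored answer can serve an entire cell. They avoid any dependence on the spread by letting a single site represent everything that lies deep inside a cluster. Their theorems cannot be applied to our problem directly, because the weighted metric is not uniformly doubling. For example, let two halfspaces have weights $1$ and $W$. A grid of spacing $1/W$ at depth $1/W$ in the heavier one contains $W^{d-1}$ points whose mutual distances are all $\Theta(1)$. We show that their two ideas can nevertheless be carried over, once the right features are chosen to play the role of the sites.

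We say that $\TT$ is a \emph{$B$-bit input} if all vertex coordinates and weights are integers of absolute value at most $2^B$. A \emph{$B$-bit point} is one whose coordinates are ratios of such integers. Hidden constants, including those in exponents, depend only on $d$.

\begin{theorem} \label{thm:main}
Fix $d \geq 2$. Let $\TT$ be a $B$-bit input consisting of $n \geq 2$ weighted simplices in $\RR^d$, and let $0 < \eps \leq 1$.
\begin{enumerate}[label=$(\roman*)$, ref=\roman*]
\item \label{item:path} Given $B$-bit points $s$ and $t$, in $(nB/\eps)^{O(1)}$ time one can either determine that $\dist(s,t)=\infty$, or compute a path from $s$ to $t$ with $(n/\eps)^{O(1)}$ segments and cost at most $(1+\eps)\dist(s,t)$.
\item \label{item:oracle} In $(nB/\eps)^{O(1)}$ time one can build a data structure that, given any two $B$-bit points $s$ and $t$, returns a value between $\dist(s,t)$ and $(1+\eps)\dist(s,t)$ using $O(\log(nB/\eps))$ arithmetic operations.
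\item \label{item:avd} Given at most $n$ sites that are $B$-bit points, the same bounds hold for reporting a $(1+\eps)$-approximate nearest site, with respect to $\dist$, of a $B$-bit query point.
\end{enumerate}
The algorithms are deterministic, and the construction times count bit operations.
\end{theorem}

Part~(\ref{item:path}) answers the question above. The simplices may be arbitrarily skinny, and the dependence on the ratio of the weights is polylogarithmic. Part~(\ref{item:oracle}) lets both endpoints vary. The query structures for weighted regions that we know of are two-dimensional, and they either fix the source~\cite{CNVW10} or depend on the shapes of the triangles~\cite{ADGMNS10}. Among obstacles in $\RR^3$, Har-Peled~\cite{Har99} gave a structure for a fixed source. The exponents in Theorem~\ref{thm:main} are large, and we have made no attempt to reduce them. The contribution is the polynomial bound itself.

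The main technical tool is the \emph{guard system} of a hyperplane arrangement (Theorem~\ref{thm:guard}). It certifies that a motion of a few points extends to a nearly rigid motion of the whole space that preserves every face of the arrangement. We use it to construct the cells of our diagram. We also use it to prove that polynomially many segments suffice for an approximate shortest path, with no dependence on coordinates or weights (Theorem~\ref{thm:links}).

Several other earlier ideas enter the proofs. Extending Lipschitz vector fields tangent to a family of strata is the subject of Mostowski's theory of Lipschitz stratifications~\cite{Mos85,Par94}, and projecting along a direction transverse to all strata is a standard device there (see, e.g.,~\cite{Val05}). Theorem~\ref{thm:guard} is an elementary version for hyperplanes with polynomial bounds. Its proof combines the projection scheme of Dobkin and Lipton~\cite{DoL76} with McShane's extension formula~\cite{McS34}. Grouping pairs of points that have nearly equal distances goes back to well-separated pair decompositions~\cite{CaK95}. Cells on which a family of affine functions is nearly constant in the relative sense are akin to the Macbeath regions used in~\cite{AFM17}.

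\subsection{Overview of Techniques} \label{sec:overview}

Steiner-point methods move each vertex of an optimal path independently to a nearby sample point. This is wasteful when the path crosses a thin and heavy slab. The entry and exit points must be placed very accurately relative to each other, although the place of the crossing hardly matters. We therefore discretize pairs of points, and we move the vertices of a path jointly.

In an AVD, a query point may move by a small fraction of its distance to the sites. We let each point of a pair move by a small fraction of its distance to each of a set of hyperplanes, measured normal to that hyperplane. We also require the difference of the two points to stay nearly the same. The input hyperplanes alone do not suffice. A point far from a thin wedge can keep its distances to both sides of the wedge while the thickness of the wedge beneath it changes by a large factor. So we project along a suitable direction, add the differences between the heights of the hyperplanes as new functions, and repeat in one dimension lower. The resulting functions are the guards.

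Rounding the values of the guards to floating-point numbers cuts $\RR^{2d}$ into polynomially many cells. A cell may be very long, but the distance is nearly constant on it. We can enumerate all the ways in which the three pairs formed by points $x,z,y$ can lie in three given cells, because these correspond to faces of an arrangement in $\RR^{3d}$. Repeated doubling then computes, for each cell, an approximately cheapest path with $1, 2, 4, \ldots$ segments.

It remains to bound the number of segments. For this we take the vertices of the guard arrangement as sites. In a ball that is well separated from the sites, the arrangement is almost a product of a line with an arrangement of one dimension less, so induction applies. A path may pass through many such balls at many scales. As in~\cite{AMVX26}, we treat all points that lie deep inside a cluster as one. Only polynomially many balls then matter.

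Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:guard} defines guard systems and derives their properties, and Section~\ref{sec:construction} constructs them. Section~\ref{sec:links} bounds the number of segments, Section~\ref{sec:algorithm} proves Theorem~\ref{thm:main}, and Section~\ref{sec:conc} lists open problems.

\section{Preliminaries} \label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the maximum norm, and $\ball(x,r)$ for a closed Euclidean ball. Logarithms are to base $2$, and $0 \cdot \infty = 0$.

\subsection{Arrangements and Links} \label{sec:arrangements}

Let $\HH$ be a finite family of affine functions on $\RR^d$, some of which may be constant. The \emph{sign vector} $\sgn(x)$ lists the signs of $f(x)$ for $f \in \HH$. The points with a given sign vector form a relatively open convex set, called a \emph{face} of the arrangement of $\HH$. A face consisting of one point is a \emph{vertex}. The closure of a bounded face is a convex hull of vertices. A \emph{weight function} for $\HH$ is a map $\omega \colon \RR^d \to (0,\infty]$ that depends only on the sign vector.

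A segment $xy$ is a \emph{link} if $f(x)f(y) \geq 0$ for all $f \in \HH$. We allow $x=y$. The relative interior of a link lies in a single face, and the weight of this face is the \emph{weight} of the link. Every segment is a union of at most $|\HH|+1$ links, so we regard every path as a sequence of links. We will repeatedly use the following fact:
\begin{equation} \label{eq:signs}
    \text{whether $xy$ is a link, and if so its weight, depends only on $\sgn(x)$ and $\sgn(y)$.}
\end{equation}

\subsection{Substitutes} \label{sec:substitutes}

Our induction needs more than a bound on cost. Let $\len(\gamma)$ be the Euclidean length of a path $\gamma$. For $0 < \theta \leq \infty$, let $\len_\theta(\gamma)$ be the total length of its links of weight at least $\theta$. A path $\gamma'$ is an \emph{$\alpha$-substitute} for $\gamma$ if it has the same endpoints and
\[
    \len_\theta(\gamma') ~\leq~ \alpha \len_\theta(\gamma) \qquad\text{for every $\theta$}.
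\]
Taking $\theta$ small gives $\len(\gamma') \leq \alpha\len(\gamma)$. Since $\cost(\gamma) = \int_0^\infty \len_\theta(\gamma)\,d\theta$, we also have $\cost(\gamma') \leq \alpha\cost(\gamma)$. Concatenating $\alpha$-substitutes for consecutive subpaths gives an $\alpha$-substitute for their union.

\subsection{Arrangement Tools} \label{sec:tools}

We rely on the following standard facts~\cite{DoL76,Ede87}.

\begin{lemma} \label{lem:arrangement}
Fix $D$. An arrangement of $M \geq 2$ affine functions on $\RR^D$ has $O(M^D)$ faces. If the coefficients are rational, then in polynomial time one can list all the faces, each with a rational sample point. One can also build, in polynomial time, a structure that finds the face containing a query point using $O(\log M)$ arithmetic operations and comparisons.
\end{lemma}

\section{The Guard System} \label{sec:guard}

Let $\HH$ be a family of affine functions on $\RR^d$. Consider a triple $(\GG,\LL,K)$, where $\GG \supseteq \HH$ is a finite family of affine functions, $\LL$ is a basis for the linear functions on $\RR^d$, and $K \geq 1$. Let $X \subset \RR^d$ be finite and nonempty, and let $\mu > 0$. A map $u_0 \colon X \to \RR^d$, which we think of as a displacement, is \emph{$\mu$-admissible} if for all $x,y \in X$, $g \in \GG$, and $\ell \in \LL$,
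\begin{equation} \label{eq:admissible}
    |\nabla g \cdot u_0(x)| ~\leq~ \mu\,|g(x)|
    \qquad\text{and}\qquad
    |\ell(u_0(x)-u_0(y))| ~\leq~ \mu\,|\ell(x-y)|.
\end{equation}
The triple is a \emph{guard system} for $\HH$ if, for all $X$ and $\mu$, every $\mu$-admissible map extends to a map $u \colon \RR^d \to \RR^d$ with the following properties.
\begin{enumerate}[label=(\roman*), ref=\roman*]
\item \label{prop:lip} \textbf{Rigidity.} The map $u$ is $K\mu$-Lipschitz.
\item \label{prop:tangent} \textbf{Tangency.} For all $f \in \HH$ and $z \in \RR^d$, we have $|\nabla f \cdot u(z)| \leq K\mu\,|f(z)|$.
\end{enumerate}

\begin{theorem} \label{thm:guard}
Every family $\HH$ of at most $m$ affine functions on $\RR^d$, where $m \geq 2$, has a guard system with $|\GG| \leq m^{O(1)}$ and $K \leq m^{O(1)}$.

If the coefficients in $\HH$ are $b$-bit rationals, with $b \geq \log m$, then the system can be computed in polynomial time and has $O(b)$-bit coefficients. If in addition $|X| \leq 2$, and $X$, $u_0$, $\mu$, and $z$ are given by $b$-bit rationals, then $u(z)$ can be computed in polynomial time and has $O(b)$ bits.
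\end{theorem}

It is essential that $K$ does not depend on the angles between the hyperplanes. We prove the theorem in Section~\ref{sec:construction}.

\subsection{Guard-System Properties} \label{sec:guard-props}

Fix a guard system $(\GG,\LL,K)$ and a weight function for $\HH$. Signs and links always refer to $\HH$. The \emph{readings} of a pair $(x,y)$ are the numbers $g(x)$ and $g(y)$ for $g \in \GG$, and $\ell(y-x)$ for $\ell \in \LL$. A pair $(x',y')$ is \emph{$\mu$-close to} $(x,y)$ if each reading $a$ of $(x,y)$ and the corresponding reading $a'$ of $(x',y')$ satisfy $|a'-a| \leq \mu|a|$.

\begin{lemma}[Transport] \label{lem:transport}
Suppose that $K\mu < 1$ and that $(x',y')$ is $\mu$-close to $(x,y)$. For every path $\gamma$ from $x$ to $y$, there is a path from $x'$ to $y'$ with the same number of links and cost at most $(1+K\mu)\cost(\gamma)$.
\end{lemma}

\begin{proof}
Set $u_0(x) = x'-x$ and $u_0(y) = y'-y$. This is consistent, because if $x=y$, then the readings $\ell(y'-x')$ vanish and $x'=y'$. Closeness says precisely that $u_0$ is $\mu$-admissible. Let $u$ be its extension, and move every vertex $z$ of $\gamma$ to $z+u(z)$. We have $f(z+u(z)) = f(z) + \nabla f\cdot u(z)$, so tangency implies that no sign changes. By~\eqref{eq:signs}, links go to links of equal weight. By rigidity, the length of each link is multiplied by at most $1+K\mu$.
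\end{proof}

The second property concerns points far from the vertices of the guard arrangement. Let $\Delta$ be any $d$-dimensional simplex. Let $Z$ be the set of vertices of the arrangement formed by $\GG$ and the facet hyperplanes of $\Delta$, and let $r(x) := \min_{z \in Z}|x-z|$.

\begin{lemma}[Product chart] \label{lem:chart}
Let $x \in \Delta\setminus Z$ and $0 < \eta \leq 1/2$, and put $\rho := \eta\, r(x)/(4(d+1)K)$. There are a hyperplane $\Sigma$ through $x$ and a map $\Psi\colon \ball(x,2\rho) \to \RR^d$ such that:
\begin{enumerate}[label=$(\roman*)$]
\item $\Psi(x) = x$, and $\Psi-\id$ is $\eta$-Lipschitz;
\item $\Psi$ is injective, and its image contains $\ball(x,\rho)$;
\item $\sgn(\Psi(p)) = \sgn(\bar p)$, where $\bar p$ is the orthogonal projection of $p$ onto $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the arrangement that defines $Z$, the face containing $x$ is bounded. By Carath\'eodory's theorem, $x$ is a convex combination of at most $d+1$ vertices of its closure. One of them, say $z$, has coefficient at least $1/(d+1)$. No function $g \in \GG$ takes both signs on this closure. Hence $|g(z)| \leq (d+1)|g(x)|$, and
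\[
    |\nabla g\cdot(x-z)| ~=~ |g(x)-g(z)| ~\leq~ \max\{|g(x)|,|g(z)|\} ~\leq~ (d+1)|g(x)|.
\]
Let $e := (x-z)/|x-z|$. Since $|x-z| \geq r(x)$, the map $x \mapsto e$ on $\{x\}$ is $\mu$-admissible for $\mu = (d+1)/r(x)$. Let $u$ be its extension, and put $\lambda := K\mu$, so that $4\lambda\rho = \eta$.

Let $\Sigma$ be the hyperplane through $x$ orthogonal to $e$. For $p = \bar p + te$ in $\ball(x,2\rho)$, define
\[
    \Psi(p) ~:=~ \bar p + t\,u(\bar p).
\]
Then $\Psi(p)-p = t(u(\bar p)-e)$, where $|t| \leq 2\rho$ and $|u(\bar p)-e| \leq 2\lambda\rho$. The two factors are $1$-Lipschitz and $\lambda$-Lipschitz, respectively, so their product is $4\lambda\rho$-Lipschitz. This proves~(i), and injectivity follows. For $q \in \ball(x,\rho)$, the map $p \mapsto q-(\Psi(p)-p)$ is a contraction of $\ball(x,2\rho)$ into itself. Its fixed point is a preimage of $q$, which proves~(ii). Finally, tangency gives $|f(\Psi(p))-f(\bar p)| \leq 2\rho\lambda|f(\bar p)| \leq |f(\bar p)|/4$ for every $f \in \HH$, and~(iii) follows.
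\end{proof}

\section{Guard-System Construction} \label{sec:construction}

We prove Theorem~\ref{thm:guard} by induction on $d$. In this section, Lipschitz constants refer to the maximum norm. Multiplying the final value of $K$ by $d$ gives the Euclidean statement. For $d=0$, take $\GG=\HH$, $\LL=\emptyset$, and $K=1$. Now let $d \geq 1$. Constant functions satisfy~\eqref{eq:admissible} and tangency automatically, so we put them in $\GG$ and otherwise ignore them.

\subsection{Choosing a Direction} \label{sec:direction}

\begin{lemma} \label{lem:direction}
There is a vector $v \in \{1,\dots,m+1\}^d$ with $|\nabla f\cdot v| \geq \|\nabla f\|/2$ for every $f \in \HH$.
\end{lemma}

\begin{proof}
Fix a nonconstant $f$, and let $i$ be a coordinate in which $\nabla f$ has largest absolute value. If all other coordinates of $v$ are fixed, then consecutive choices of $v_i$ change $\nabla f\cdot v$ by $\|\nabla f\|$. At most one of these choices violates the inequality. Altogether, at most $m(m+1)^{d-1}$ of the $(m+1)^d$ vectors are excluded.
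\end{proof}

Write each $z \in \RR^d$ as $z = (\bar z,0) + \hat z\,v$, with $\bar z \in \RR^{d-1}$ and $\hat z \in \RR$. The linear map $z \mapsto (\bar z,\hat z)$ and its inverse both have norm at most $m+2$. Admissibility and tangency are unaffected by a linear change of coordinates, or by rescaling a function. We therefore work in the coordinates $(\bar z,\hat z)$, at the price of a factor $(m+2)^2$ in the Lipschitz constant. After dividing each $f \in \HH$ by $\nabla f\cdot v$, we have
\[
    f(z) ~=~ \hat z - \xi_f(\bar z).
\]
Here $\xi_f$ is affine, and by Lemma~\ref{lem:direction} its partial derivatives are at most $2$ in absolute value. Thus $\xi_f$ is $2d$-Lipschitz and $f$ is $(2d+1)$-Lipschitz.

By induction, let $(\GG',\LL',K')$ be a guard system on $\RR^{d-1}$ for the at most $m^2$ functions $\xi_f-\xi_{f'}$, where $f,f' \in \HH$. Regarding functions of $\bar z$ as functions of $z$, define
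\[
    \GG := \HH \cup \GG', \qquad
    \LL := \LL' \cup \{z \mapsto \hat z\}, \qquad
    K := (4d+1)(m+2)^2K'.
\]

\subsection{Extending a Displacement} \label{sec:extension}

\begin{lemma} \label{lem:extension}
The triple $(\GG,\LL,K)$ is a guard system for $\HH$.
\end{lemma}

\begin{proof}
Let $u_0 = (\bar u_0,\hat u_0)$ be $\mu$-admissible on $X$. If $x,y \in X$ and $\bar x = \bar y$, then~\eqref{eq:admissible}, applied to the basis $\LL'$, gives $\bar u_0(x) = \bar u_0(y)$. So $\bar u_0$ defines a map on the projection of $X$, and this map is $\mu$-admissible for $(\GG',\LL',K')$. Let $\bar u\colon \RR^{d-1}\to\RR^{d-1}$ be its extension. Put
\[
    \Lambda := K'\mu, \qquad \Lambda' := (4d+1)\Lambda, \qquad
    \varphi_f(z) := \nabla\xi_f\cdot\bar u(\bar z).
\]
Since $\bar u$ is $\Lambda$-Lipschitz, the functions $\varphi_f \pm \Lambda|f|$ are $\Lambda'$-Lipschitz. Tangency of $\bar u$, together with the identity $\xi_f-\xi_{f'} = f'-f$, gives
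\begin{equation} \label{eq:compatible}
    |\varphi_f(z)-\varphi_{f'}(z)| ~\leq~ \Lambda\,|f'(z)-f(z)| ~\leq~ \Lambda|f(z)|+\Lambda|f'(z)|.
\end{equation}
Admissibility of $u_0$ gives, for $x,y \in X$ and $f \in \HH$,
\begin{equation} \label{eq:data}
    |\hat u_0(x)-\varphi_f(x)| ~\leq~ \Lambda|f(x)|
    \qquad\text{and}\qquad
    |\hat u_0(x)-\hat u_0(y)| ~\leq~ \Lambda'\|x-y\|.
\end{equation}
Define $u(z) := (\bar u(\bar z),\hat u(z))$, where
\begin{equation} \label{eq:formula}
    \hat u(z) ~:=~ \min\Bigl\{\, \min_{f \in \HH}\bigl(\varphi_f(z)+\Lambda|f(z)|\bigr),~
        \min_{x \in X}\bigl(\hat u_0(x)+\Lambda'\|z-x\|\bigr) \Bigr\}.
\end{equation}
By~\eqref{eq:data}, the minimum at a point $x \in X$ equals $\hat u_0(x)$, so $u$ extends $u_0$. Every term in~\eqref{eq:formula} is $\Lambda'$-Lipschitz. Hence so is $u$, and in the original coordinates it is $K\mu$-Lipschitz.

For tangency, fix $f \in \HH$ and note that $\nabla f\cdot u(z) = \hat u(z)-\varphi_f(z)$. By definition, this is at most $\Lambda|f(z)|$. For the opposite bound, we check that each term in~\eqref{eq:formula} is at least $\varphi_f(z)-\Lambda|f(z)|$. For the term of a function $f' \in \HH$, this follows from~\eqref{eq:compatible}. For the term of a point $x \in X$, Eq.~\eqref{eq:data} and the Lipschitz bound give
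\[
    \hat u_0(x)+\Lambda'\|z-x\|
        ~\geq~ \varphi_f(x)-\Lambda|f(x)|+\Lambda'\|z-x\|
        ~\geq~ \varphi_f(z)-\Lambda|f(z)|.
\]
Thus $|\nabla f\cdot u(z)| \leq \Lambda|f(z)| \leq K\mu|f(z)|$.
\end{proof}

\subsection{Size and Construction Time} \label{sec:guard-size}

The recursion has depth $d$, and each level at most squares the number of functions. So $|\GG|$ and $K$ are $m^{O(1)}$. The vector $v$ can be found by exhaustive search. At each level, every new coefficient is a rational expression of constant size in the old coefficients and $v$. Likewise, each term in~\eqref{eq:formula} is obtained from its inputs by a constant number of arithmetic operations and comparisons. Bit lengths therefore grow by a constant factor per level. This completes the proof of Theorem~\ref{thm:guard}.

\section{Paths with Few Links} \label{sec:links}

In this section the coefficients and weights are arbitrary real numbers, and infinite weights are allowed.

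\begin{theorem} \label{thm:links}
Let $\HH$ be a family of at most $m$ affine functions on $\RR^d$, where $m \geq 2$. Let $\omega$ be a weight function for $\HH$, and let $0 < \eps \leq 1$. Every path has a $(1+\eps)$-substitute with $(m/\eps)^{O(1)}$ links.
\end{theorem}

The proof is by induction on $d$, the case $d=0$ being trivial. Put $\eta := \eps/7$. Let $k' = (m/\eps)^{O(1)}$ be the number of links that suffices for a $(1+\eta)$-substitute in dimension $d-1$. We first treat arrangements that are invariant in one direction, then short paths far from the vertices of the guard arrangement, and finally arbitrary paths.

\subsection{Product Arrangements} \label{sec:product}

Let $\Sigma$ be a hyperplane, which we call horizontal, and let $\bar p$ be the orthogonal projection of $p$ onto it. The \emph{product arrangement} over $\Sigma$ consists of the functions $p \mapsto f(\bar p)$ for $f \in \HH$, with the weight function $p \mapsto \omega(\bar p)$.

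\begin{lemma} \label{lem:product}
In the product arrangement, every path has a $(1+\eta)$-substitute with at most $2k'+1$ links.
\end{lemma}

\begin{proof}
Let $p_0$ be a point of least weight on the path, and make it a vertex. Suppose that the $i$th link has weight $w_i$, horizontal length $a_i$, and signed vertical displacement $t_i$. Its length is $c_i = |(a_i,t_i)|$.

Project the path onto $\Sigma$, and apply the induction hypothesis separately to the parts before and after $\bar p_0$. This gives a path in $\Sigma$ that passes through $\bar p_0$ and has at most $2k'$ links. Its lengths $a'_j$ and weights $w'_j$, indexed by $j \geq 1$, satisfy
\begin{equation} \label{eq:supply}
    \sum_{j \,:\, w'_j \geq \theta} a'_j ~\leq~ (1+\eta)\sum_{i \,:\, w_i \geq \theta} a_i
    \qquad\text{for all $\theta$}.
\end{equation}
We claim that there are numbers $q_{ij} \geq 0$ such that
\[
    a'_j = (1+\eta)\sum_i q_{ij}a_i, \qquad
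    \sum_{j \geq 1} q_{ij} \leq 1, \qquad
    \text{and}\qquad q_{ij}=0 \text{ unless } w_i \geq w'_j.
\]
To see this, regard $a'_j$ as a demand and $(1+\eta)a_i$ as a supply. Serve the demands in order of nonincreasing weight, each from supplies of at least its own weight. By~\eqref{eq:supply} with $\theta = w'_j$, enough supply remains when demand $j$ is reached.

Put $q_{i0} := 1-\sum_{j\geq1}q_{ij}$, and let $t'_j := \sum_i q_{ij}t_i$ for $j \geq 0$. Lift the new path by giving its $j$th link the vertical displacement $t'_j$, and insert a vertical link with displacement $t'_0$ over $\bar p_0$. Since $\sum_{j \geq 0}t'_j = \sum_i t_i$, the lifted path joins the original endpoints. For $j \geq 1$, the $j$th link has weight $w'_j$ and length
\[
    \Bigl|\sum_i q_{ij}\bigl((1+\eta)a_i,\,t_i\bigr)\Bigr| ~\leq~ (1+\eta)\sum_i q_{ij}c_i.
\]
The vertical link has length at most $\sum_i q_{i0}c_i$, and its weight is at most every $w_i$. So a new link of weight at least $\theta$ draws only on old links of weight at least $\theta$. As $\sum_{j \geq 0}q_{ij}=1$, the total length of these new links is at most $(1+\eta)\sum_{i\,:\,w_i \geq \theta}c_i$.
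\end{proof}

\subsection{Short Paths} \label{sec:short}

Let $\gamma$ be the path to be replaced. Fix a guard system for $\HH$ as in Theorem~\ref{thm:guard} and a simplex $\Delta$ containing $\gamma$. Define $Z$ and $r(\cdot)$ as in Section~\ref{sec:guard-props}. We call the points of $Z$ \emph{sites}; there are $m^{O(1)}$ of them. Set
\[
    \kappa ~:=~ \frac{\eta}{24(d+1)K}.
\]

\begin{lemma} \label{lem:short}
A path that starts at $x \in \Delta\setminus Z$ and has length at most $3\kappa\,r(x)$ has a $(1+4\eta)$-substitute with at most $2k'+1$ links.
\end{lemma}

\begin{proof}
Take $\Sigma$, $\Psi$, and $\rho = 6\kappa\,r(x)$ from Lemma~\ref{lem:chart}. The path has length at most $\rho/2$, so it lies in the image of $\Psi$. Apply $\Psi^{-1}$ to its vertices. By Lemma~\ref{lem:chart}(iii) and~\eqref{eq:signs}, each link becomes a link of the same weight in the product arrangement over $\Sigma$. Its length is multiplied by at most $1/(1-\eta)$.

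Replace the resulting path using Lemma~\ref{lem:product}. The replacement starts at $x$ and has length at most $\frac{1+\eta}{1-\eta}\cdot\frac{\rho}{2} \leq \rho$, so it lies in the domain of $\Psi$. Applying $\Psi$ to its vertices again preserves links and weights, and it multiplies lengths by at most $1+\eta$. The overall factor is $(1+\eta)^2/(1-\eta) \leq 1+4\eta$, since $\eta \leq 1/5$.
\end{proof}

\subsection{Cells and Deep Clusters} \label{sec:clusters}

We may assume that $\gamma$ avoids the sites. Indeed, discard its links of length zero, make each visit to a site a vertex, and delete closed subpaths until no site is visited twice. Cutting at the sites gives at most $|Z|+1$ subpaths. Retain the first and last link of each. What remains of each subpath is disjoint from $Z$ and can be treated separately. This increases the final bound by a factor of $m^{O(1)}$.

\paragraph{Pieces and arcs.}
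Cut $\gamma$ into consecutive \emph{pieces} $\gamma_1,\dots,\gamma_I$. The piece that starts at $y$ has length $\kappa\,r(y)$, except that the last piece may be shorter. There are finitely many pieces, because $r$ is bounded away from zero on $\gamma$. For $1 \leq i < I$, let $x_i$ be a point of least weight on $\gamma_i$. Let $x_0$ and $x_I$ be the endpoints of $\gamma$. The subpath $\delta_i$ from $x_{i-1}$ to $x_i$ is called an \emph{arc}. It lies in at most two consecutive pieces, the first of which contains $x_{i-1}$. Since $r$ is $1$-Lipschitz and $\kappa \leq 1/4$,
\begin{equation} \label{eq:pieces}
    \len(\delta_i) \leq 3\kappa\,r(x_{i-1}) \quad (1 \leq i \leq I)
    \qquad\text{and}\qquad
    \len(\gamma_i) \geq \frac{\kappa\,r(x_i)}{2} \quad (1 \leq i < I).
\end{equation}
Thus Lemma~\ref{lem:short} applies to every arc. If $I=1$ we are done. In general $I$ may be huge, so we must discard most of the arcs.

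\paragraph{Classes.}
Assign to each of $x_1,\dots,x_{I-1}$ a nearest site. Put two indices in the same \emph{group} if their points have the same assigned site and lie in the same face of $\HH$. The number $P$ of groups is $m^{O(1)}$. Let $\sigma := \eta\kappa/(4P)$.

Consider a group, and let $R$ be the largest value of $r(x_i)$ in it. An index $i$ of the group is \emph{deep} if $r(x_i) \leq \sigma R$. The deep indices of the group form a single \emph{class}. The other indices are divided into classes according to the integer $j = \lfloor\log r(x_i)\rfloor$ and the cell that contains $x_i$ in a cubical grid whose cells have diameter $\eta\kappa2^j$. There are $O(\log(1/\sigma))$ possible values of $j$. For each of them, the points lie within distance $2^{j+1}$ of the group's site, so they occupy $O((\eta\kappa)^{-d})$ cells. The total number of classes is therefore $T = (m/\eps)^{O(1)}$.

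\paragraph{Shortcuts.}
Form a new path as follows, beginning with the arc $\delta_1$. Upon arriving at a point $x_i$ with $i<I$, let $i'$ be the largest index in the class of $i$. \emph{Jump} along the segment from $x_i$ to $x_{i'}$, and continue along $\delta_{i'+1}$. No class is used twice, so there are at most $T$ jumps and $T+1$ arcs. A jump has both endpoints in one face, so it is a link of weight $\omega(x_i)$.

\begin{lemma} \label{lem:jumps}
For every $\theta$, the jumps of weight at least $\theta$ have total length at most $3\eta\len_\theta(\gamma)$.
\end{lemma}

\begin{proof}
Consider such a jump from $x_i$, where $i$ is not deep. By~\eqref{eq:pieces}, its length is at most $\eta\kappa\,r(x_i) \leq 2\eta\len(\gamma_i)$. All of $\gamma_i$ has weight at least $\omega(x_i) \geq \theta$, and different jumps use different pieces. These jumps therefore contribute at most $2\eta\len_\theta(\gamma)$.

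Now consider such a jump within the deep class of a group. Its length is at most $2\sigma R$. Let $i^*$ be an index of the group with $r(x_{i^*}) = R$. The point $x_{i^*}$ lies in the same face as the jump, so all of $\gamma_{i^*}$ has weight at least $\theta$. Hence $\len_\theta(\gamma) \geq \kappa R/2$, and the jump has length at most $(\eta/P)\len_\theta(\gamma)$. There are at most $P$ jumps of this kind.
\end{proof}

Finally, replace each retained arc by the substitute of Lemma~\ref{lem:short}. The retained arcs are nonoverlapping subpaths of $\gamma$. So the resulting path $\gamma'$ satisfies
\[
    \len_\theta(\gamma') ~\leq~ (1+4\eta)\len_\theta(\gamma)+3\eta\len_\theta(\gamma) ~=~ (1+\eps)\len_\theta(\gamma)
\]
for every $\theta$. It has at most $(T+1)(2k'+1)+T = (m/\eps)^{O(1)}$ links. This proves Theorem~\ref{thm:links}.

\section{Approximate Shortest Paths} \label{sec:algorithm}

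We can now prove Theorem~\ref{thm:main}. Decreasing $\eps$ by a factor of at most two, assume that $1/\eps$ is an integer. Each simplex of $\TT$ is the solution set of $O(1)$ linear equations and inequalities with $O(B)$-bit integer coefficients. Let $\HH$ consist of the corresponding affine functions, together with those defining the facets of the cube $[-2^B,2^B]^d$. Then $|\HH| = O(n)$, and $\omega$ is a weight function for $\HH$. Compute a guard system $(\GG,\LL,K)$ using Theorem~\ref{thm:guard}.

In this section, put $\eta := \eps/8$. Let $k = 2^h$ be the bound of Theorem~\ref{thm:links} for $(1+\eta)$-substitutes, rounded up to a power of two. Thus $h = O(\log(n/\eps))$. Set
\[
    J := \lceil 2K(h+3)/\eta\rceil, \qquad \mu := 1/J, \qquad \alpha := 1+K\mu.
\]
Then $J = (n/\eps)^{O(1)}$, $K\mu<1$, and $\alpha^{h+3} \leq 1+\eta$.

\subsection{Bounding the Readings} \label{sec:rounding}

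We first show that only a bounded range of magnitudes is needed.

\begin{lemma} \label{lem:rounding}
There is an integer $E = O(B+\log(n/\eps))$ with the following property. Any two $B$-bit points $s,t$ with $\dist(s,t)<\infty$ are joined by a path $x_0,\dots,x_k$ with $k$ links and cost at most $(1+\eta)^3\dist(s,t)$, such that every reading of every pair $(x_i,x_j)$ is either zero or has absolute value in $[2^{-E},2^E)$.
\end{lemma}

\begin{proof}
It suffices to find such a path whose vertices have $O(B+\log(n/\eps))$-bit rational coordinates, since its readings are then rationals with the same bound on their bit length. This is trivial if $s=t$. Otherwise $\dist(s,t) \geq |s-t| \geq 2^{-2B}$. By Theorem~\ref{thm:links}, there is a path with at most $k$ links and cost at most $(1+\eta)^2\dist(s,t)$. Discard its links of length zero. The remaining links have finite weight, hence weight at most $2^B$, and they lie in the cube.

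Let $x$ be an interior vertex of this path. Write $x = \sum_j c_jz_j$ as a convex combination, with positive coefficients, of at most $d+1$ vertices of the closure of its face. The points $z_j$ have $O(B)$-bit coordinates. For an integer $Q$, put $q_j := \lceil Qc_j\rceil \geq 1$, and replace $x$ by $x' := \sum_j q_jz_j/\sum_j q_j$. No function of $\HH$ takes both signs on the points $z_j$, so $\sgn(x') = \sgn(x)$. Moreover, $|x'-x| = O(2^B/Q)$.

By~\eqref{eq:signs}, all links keep their weights, and the cost increases by $O(k2^{2B}/Q)$. For a suitable $Q = O(k2^{4B}/\eta)$, this is at most $\eta\dist(s,t)$. Finally, repeat the last vertex until there are exactly $k$ links.
\end{proof}

\subsection{Cells and Representatives} \label{sec:cells}

Define the \emph{bins} to be the set $\{0\}$, the intervals
\[
    \bigl[\,i\,2^e/J,~(i+1)\,2^e/J\,\bigr)
    \qquad\text{for integers $-E \leq e < E$ and $J \leq i < 2J$},
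\]
and the negatives of these intervals. They cover all the values allowed by Lemma~\ref{lem:rounding}. Any two numbers $a,a'$ in the same bin satisfy $|a'-a| \leq \mu|a|$. A pair $(x,y)$ is \emph{regular} if each of its readings lies in some bin.

Each reading is an affine function on $\RR^{2d}$. Let $\FF$ consist of all differences between a reading and an endpoint of a bin. Then $|\FF| = O((|\GG|+d)EJ) = (nB/\eps)^{O(1)}$. In each face of the arrangement of $\FF$, either all pairs are regular or none is. We call the faces of the first kind \emph{cells}, and we write $[x,y]$ for the cell containing a regular pair $(x,y)$. Two pairs in the same cell are $\mu$-close to each other, so Lemma~\ref{lem:transport} moves paths between them with a loss of at most a factor $\alpha$. The sample point of a cell $\tau$ is its \emph{representative}, denoted by $(x_\tau,y_\tau)$.

A triple of cells $(\tau,\tau_1,\tau_2)$ is a \emph{junction} if there are points $x,z,y$ with
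\[
    \tau = [x,y], \qquad \tau_1 = [x,z], \qquad \tau_2 = [z,y].
\]
We call $(x,z,y)$ a \emph{witness} of the junction. Substituting each of these three pairs into the functions of $\FF$ gives $3|\FF|$ affine functions on $\RR^{3d}$. A face of their arrangement determines the face of $\FF$ containing each of the three pairs. Thus, by Lemma~\ref{lem:arrangement}, we can list all cells and all junctions, with rational representatives and witnesses, in $(nB/\eps)^{O(1)}$ time.

\subsection{The Distance Table} \label{sec:table}

For $0 \leq j \leq h$ and each cell $\tau$, we compute a value $A_j(\tau)$. If $x_\tau y_\tau$ is not a link, or has infinite cost, let $A_0(\tau) := \infty$. Otherwise, let $A_0(\tau)$ be a dyadic rational of polynomial bit length with
\[
    \cost(x_\tau y_\tau) ~\leq~ A_0(\tau) ~\leq~ \alpha\cost(x_\tau y_\tau).
\]
For $j \geq 1$, set
\[
    A_j(\tau) ~:=~ \min\bigl\{A_{j-1}(\tau_1)+A_{j-1}(\tau_2) ~:~ (\tau,\tau_1,\tau_2)\text{ is a junction}\bigr\},
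\]
where $\min\emptyset=\infty$, and record a witness of a minimizing junction.

\begin{lemma} \label{lem:table}
Let $0 \leq j \leq h$.
\begin{enumerate}[label=$(\roman*)$]
\item If $(x,y)$ is regular and $A_j([x,y])<\infty$, then there is a path from $x$ to $y$ with $2^j$ links and cost at most $\alpha^{j+1}A_j([x,y])$.
\item If $\gamma$ is a path from $x$ to $y$ with $2^j$ links, and every pair of its vertices is regular, then $A_j([x,y]) \leq \alpha^2\cost(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$. Let $\tau = [x,y]$.

(i) For $j=0$, transport the link $x_\tau y_\tau$ to the pair $(x,y)$ by Lemma~\ref{lem:transport}. For $j \geq 1$, let $(x^*,z^*,y^*)$ be the recorded witness. By induction, we obtain paths from $x^*$ to $z^*$ and from $z^*$ to $y^*$, each with $2^{j-1}$ links, of total cost at most $\alpha^jA_j(\tau)$. Concatenate them. Since $(x^*,y^*) \in \tau$, we can transport the result to $(x,y)$, losing one more factor $\alpha$.

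(ii) For $j=0$, transporting $\gamma$ to the representative shows that $x_\tau y_\tau$ is a link of cost at most $\alpha\cost(\gamma)$. Hence $A_0(\tau) \leq \alpha^2\cost(\gamma)$. For $j \geq 1$, let $z$ be the middle vertex of $\gamma$. Then $(\tau,[x,z],[z,y])$ is a junction, and the claim follows by applying the induction hypothesis to the two halves.
\end{proof}

\subsection{Queries and Storage} \label{sec:queries}

Every pair $(s,t)$ of $B$-bit points is regular, provided that the constant in $E$ is large enough. Define
\[
    D(s,t) ~:=~ \alpha^{h+1}A_h([s,t]).
\]
Lemma~\ref{lem:table}(i) gives $\dist(s,t) \leq D(s,t)$. In particular, $D(s,t) = \infty$ whenever $\dist(s,t) = \infty$. If the distance is finite, then Lemma~\ref{lem:table}(ii), applied to the path of Lemma~\ref{lem:rounding}, gives
\[
    D(s,t) ~\leq~ \alpha^{h+3}(1+\eta)^3\dist(s,t) ~\leq~ (1+\eta)^4\dist(s,t) ~\leq~ (1+\eps)\dist(s,t).
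\]
We store this value with each cell, together with a point-location structure for $\FF$. A query takes $O(\log|\FF|) = O(\log(nB/\eps))$ operations, as required in Theorem~\ref{thm:main}(\ref{item:oracle}).

For nearest-site queries, substitute $y=p$ into the functions of $\FF$, for each site $p$. This gives at most $n|\FF|$ affine functions on $\RR^d$. As $x$ ranges over one face of their arrangement, each pair $(x,p)$ stays in one face of $\FF$. If all these pairs are regular, store with the face a site $p^*$ that minimizes $A_h([x,p])$. For a $B$-bit query point $q$ in that face and any site $p$,
\[
    \dist(q,p^*) ~\leq~ D(q,p^*) ~\leq~ D(q,p) ~\leq~ (1+\eps)\dist(q,p).
\]
This is an AVD with one representative site per face. Point location gives the query bound in Theorem~\ref{thm:main}(\ref{item:avd}).

\subsection{Construction Time} \label{sec:time}

There are $(nB/\eps)^{O(1)}$ cells and junctions, and the table has $h+1$ levels. Every finite entry is a sum of at most $k$ dyadic rationals of polynomial bit length. The table and the point-location structures are therefore computed in $(nB/\eps)^{O(1)}$ time, which also bounds their storage.

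To report a path from $s$ to $t$ when $D(s,t)<\infty$, carry out the recursion in the proof of Lemma~\ref{lem:table}(i). It makes fewer than $2k$ calls and produces a path with $k = (n/\eps)^{O(1)}$ links and cost at most $D(s,t)$. Each vertex is transported at most $h+1$ times. The data defining each transport are $s$, $t$, representatives, and witnesses, all of polynomial bit length. By Theorem~\ref{thm:guard}, a transport takes polynomial time and multiplies the maximum bit length by at most a constant. Since $h = O(\log(n/\eps))$, the total growth is a factor of $(n/\eps)^{O(1)}$. This proves part~(\ref{item:path}) and completes the proof of Theorem~\ref{thm:main}.

\section{Concluding Remarks and Open Problems} \label{sec:conc}

We have shown that the weighted region problem has an FPTAS in every fixed dimension, and that approximate two-point queries can be answered in logarithmically many operations after polynomial preprocessing. The geometric fact behind both results is Lemma~\ref{lem:transport}. It does not depend on the weights, so one guard system serves every assignment of weights to the arrangement.

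Our algorithm is not strongly polynomial. The bound of Theorem~\ref{thm:links} is free of $B$, but the number of bins is not. Can the table also skip long ranges of scales, so that $(n/\eps)^{O(1)}$ arithmetic operations suffice?

The projection step squares the number of functions, so our exponents grow exponentially with $d$ and are large even for $d=3$. It would be interesting to find guard systems of size $m^{O(d)}$, with an absolute constant in the exponent, and to obtain a low-degree running time in three dimensions. Finally, does an exact shortest path in three-dimensional weighted regions always have polynomially many segments, as it does in the plane?

\section*{AI Statement}

This manuscript, including its proofs, was produced by an AI system. It has not been refereed.

\end{document}
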